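\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,latexsym}

\title{A construction of three-dimensional Wente tori in Euclidean four-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\del}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\maketitle

\section{Introduction}

The compact surfaces which can be immersed in $\R^3$ with constant mean curvature have been known for some time. The round sphere is the only example of genus $0$ \cite{Hop} and the only embedded one \cite{Ale}. H. Wente discovered immersed tori \cite{Wen}, whose structure was then clarified in \cite{Abr} and \cite{Pin-Ste}, and N. Kapouleas produced examples of every higher genus \cite{Kap-1}, \cite{Kap-2}.

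\medskip

Much less is known about compact hypersurfaces of $\R^{n+1}$ when $n\geq 3$. Embedded examples are still round, while immersed spheres which are not round were found by W.-Y. Hsiang, Z.-H. Teng and W.-C. Yu \cite{Hsi}, \cite{Hsi-Ten-Yu}. Gluing methods have been carried over to these dimensions by M. Jleli \cite{Jle} and by C. Breiner and N. Kapouleas \cite{Bre-Kap}. However, a compact hypersurface assembled from spheres and Delaunay tubes is a connected sum of copies of $S^1\times S^{n-1}$. These sums exhaust the orientable surfaces when $n=2$, but they have free fundamental group when $n\geq 3$. To our knowledge, no compact aspherical example is known for any $n\geq 3$. In particular, it has remained open whether Wente's theorem has an analogue for a torus $T^n$ of higher dimension.

\medskip

We settle this problem for $n=3$. We prove that {\em the torus $T^3$ admits infinitely many pairwise nonhomothetic immersions in $\R^4$ with constant mean curvature} (Theorem~\ref{th:main}).

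\medskip

Three ingredients enter the proof~:
\begin{itemize}
\item[(i)] The passage to an orbit space, as in the work of W.-Y. Hsiang and H. B. Lawson \cite{Hsi-Law}. We use the circle action $(z_1,z_2)\mapsto (e^{it}z_1,e^{i\tau t}z_2)$ on $\C^2$, where $\tau$ is a large integer.

\item[(ii)] Wente's way of closing a surface \cite{Wen}, in which one period is made to vanish and the other one, which is an angle of rotation, is made a rational multiple of $2\pi$.

\item[(iii)] The perturbation of thin tubes whose radius avoids a sequence of resonant values, as in the work of R. Mazzeo and F. Pacard on tubes about closed geodesics \cite{Maz-Pac}.
\end{itemize}

Let us describe how they fit together. The orbit space is three-dimensional and still has a rotational symmetry. We take a closed curve $\gamma$ in one of its meridian planes and the tube of radius $\e$ about $\gamma$. We then open this tube into a coil, by rotating it through the angle $\pi\e^2$ each time it winds once around $\gamma$. This slow drift changes the mean curvature by a term of the same size as the contribution of the curvature of $\gamma$. The bounded terms in the mean curvature cancel exactly when $\gamma$ solves a certain ordinary differential equation. For $\tau$ large, this equation is a perturbation of one which can be integrated with elliptic functions, and averaging yields a nondegenerate closed solution. The coil can then be corrected so that its mean curvature is constant, and it closes up when $\e^2$ is rational.

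\medskip

The curve $\gamma$ is a relative of Euler's figure eight elastica, which rotates rigidly under the vortex filament flow \cite{Has}. The idea that constant mean curvature tori of $\R^3$ can condense on moving vortex filaments is, as far as we know, due to U. Pinkall.

\medskip

In the round sphere $S^4$, minimal three-dimensional tori have been obtained by A. Carlotto and M. Schulz \cite{Car-Sch}, and T. Wang has used weighted circle actions to produce minimal Seifert fibered hypersurfaces \cite{Wan}. The tori of \cite{Car-Sch} are invariant under $O(2)\times O(2)$. This has no counterpart in Euclidean space, where no constant mean curvature torus is invariant under the rotations about a subspace of codimension $2$ (Proposition~\ref{pr:obs}). Thus one cannot simply spin a surface about a plane, and the twist $\tau\neq 0$ is essential.

\medskip

The case of $T^n$ for $n\geq 4$ is not settled here. Proposition~\ref{pr:obs} shows that, in these dimensions, no torus action can reduce the problem to a problem about surfaces.

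\medskip

Finally, our tori persist in real and complex hyperbolic space, for all large values of the mean curvature (Corollary~\ref{co:amb}).

\section{Invariant hypersurfaces}

Throughout, the mean curvature is the divergence of the unit normal. Thus a round cylinder of radius $\e$ in $\R^3$, with its outward normal, has mean curvature $1/\e$.

\subsection{The orbit space}

We fix an integer $\tau\geq 1$ and set
\[
G_t(z_1,z_2):=(e^{it}z_1,e^{i\tau t}z_2), \qquad t\in S^1=\R/2\pi\Z .
\]
Each orbit in $\{z_1\neq 0\}$ meets the half space
\[
Q:=\{(x,\zeta)\ :\ x>0,\ \zeta=y+iv\in\C\}
\]
exactly once, and transversally. Its length is $2\pi V$, where
\[
V:=\sqrt{x^2+\tau^2|\zeta|^2}.
\]
The projection onto $Q$ along the orbits is a Riemannian submersion for the metric
\[
g:=dx^2+dy^2+dv^2-\frac{\tau^2}{V^2}\,(y\,dv-v\,dy)^2 .
\]
Let $P:\Sigma\to Q$ be an immersed surface, with unit normal $N$ and mean curvature $H_g$ with respect to $g$. Then $(p,t)\mapsto G_t(P(p))$ is an immersion of $\Sigma\times S^1$ in $\R^4$. Computing the divergence of the horizontal lift of $N$, we see that its mean curvature is
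\begin{equation}
\calH:=H_g+N(\log V).
\label{eq:H}
\end{equation}
Our task is therefore to find an immersed two-dimensional torus in $Q$ on which $\calH$ is constant.

\medskip

Both $g$ and $V$ are invariant under
\[
R_\beta(x,\zeta):=(x,e^{i\beta}\zeta) \qquad\mbox{and}\qquad S(x,\zeta):=(x,\bar\zeta).
\]
We denote by $Z:=y\,\del_v-v\,\del_y$ the Killing field which generates $R_\beta$. The fixed point set of $S$ is the half plane $\Pi:=\{v=0\}$, on which $g$ induces the Euclidean metric. Its unit normal is $(V/x)\,\del_v$.

\medskip

Near any compact subset of $\Pi$, we use Fermi coordinates $(q,u)$, where $q=(x,y)\in\Pi$ is the foot point and $u$ is the signed distance to $\Pi$. In these coordinates $S$ is the map $u\mapsto -u$. Hence
\begin{equation}
g=|dq|^2+du^2+{\mathcal O}(u^2),\qquad V=V(q)+{\mathcal O}(u^2),\qquad Z=k(q)\,\del_u+{\mathcal O}(u),
\label{eq:fermi}
\end{equation}
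where the remainders are smooth and
\[
k:=\frac{x\,y}{V}.
\]

\subsection{An obstruction}

The next result is not used in the construction, but it explains our choice of symmetry group.

\begin{proposition}
Let $n\geq 2$ and let $T^n$ be immersed in $\R^{n+1}$ with constant mean curvature. Then the immersion is not equivariant with respect to a circle acting on $\R^{n+1}$ by the rotations about a subspace of codimension $2$. If it is equivariant with respect to a torus of dimension $n-2$, acting effectively on $T^n$ and isometrically on $\R^{n+1}$, then $n\leq 3$.
\label{pr:obs}
\end{proposition}
{\bf Proof :} Assume that there is such a circle action, and let $X$ be its generator on $T^n$. Choose closed invariant $1$-forms $\alpha_1,\ldots,\alpha_n$ whose exterior product has nonzero integral. The functions $\alpha_j(X)$ are constant. If $X$ had a zero, they would all vanish, and the product would vanish on the dense set $\{X\neq 0\}$. Hence $X$ has no zero, and the hypersurface does not meet the axis.

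\medskip

Let $(r,\psi)$ be polar coordinates about the axis. The contraction of $\nabla\log r$ with the volume form is $d\psi\wedge dx_3\wedge\cdots\wedge dx_{n+1}$, which is exact away from the axis. So $\nabla\log r$ is divergence free and its flux through the hypersurface is $0$. The mean curvature being constant, the tangential divergence of $\nabla\log r$ has integral $0$. Since $N$ is orthogonal to $\del_\psi$, this tangential divergence is
\[
-\nabla^2\log r\,(N,N)=r^{-2}\,(N\cdot\nabla r)^2 .
\]
It is nonnegative, and positive where $r$ is maximal. This is a contradiction.

\medskip

In the second statement, the action on $\R^{n+1}$ has finite kernel, so that $SO(n+1)$ contains a torus of dimension $n-2$. This forces $n\leq 5$. For $n=4$ or $5$ this torus is maximal, and it contains a circle of the type just excluded. \hfill $\Box$

\section{Profile curves}

\subsection{The equation}

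We identify $\Pi$ with a half plane of $\C$ by writing $q=x+iy$. Let $\gamma:\R/\ell\Z\to\Pi$ be a closed immersed curve, parameterized by arc length $s$. We denote by $\vec t$ its unit tangent, we set $\vec n:=-i\,\vec t$, and we define its curvature $\kappa$ by
\[
\del_s\vec t=-\kappa\,\vec n,\qquad \del_s\vec n=\kappa\,\vec t .
\]
The equation which will come out of \S 4 is
\begin{equation}
\calE(\gamma):=\kappa+\del_{\vec n}\log V-k=0 .
\label{eq:E}
\end{equation}
The differential at $\phi=0$ of $\phi\mapsto\calE(\gamma+\phi\,\vec n)$ is denoted by $J$. It is a second order ordinary differential operator with leading term $-\del_s^2$.

\begin{definition}
A closed immersed solution of (\ref{eq:E}) is called a profile curve. It is nondegenerate if $J\phi=0$ has no $\ell$-periodic solution other than $0$.
\end{definition}

If the curve is traversed with speed $V$, then (\ref{eq:E}) is equivalent to
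\[
\ddot q=V\,\nabla V+i\,x\,y\,\dot q,\qquad |\dot q|=V,
\]
that is,
\[
\ddot x=x-x\,y\,\dot y,\qquad \ddot y=\tau^2\,y+x\,y\,\dot x,\qquad \dot x^2+\dot y^2=x^2+\tau^2y^2 .
\]
We set $\mu:=1/\tau$, $a:=x/\tau$, $p:=\dot x/\tau$ and $b:=y$, and we multiply the time by $\tau$. In this section, a prime denotes the derivative with respect to the new time. The system becomes
\begin{equation}
a'=\mu\,p,\qquad p'=\mu\,a-a\,b\,b',\qquad b''=(1+a\,p)\,b,
\label{eq:sys}
\end{equation}
restricted to the invariant hypersurface
\begin{equation}
p^2+b'^2=a^2+b^2 .
\label{eq:en}
\end{equation}
It makes sense for all real $\mu$, and it is unchanged when $b$ is replaced by $-b$. The quantity $c:=p+\frac12\,a\,b^2$ satisfies
\begin{equation}
c'=\mu\,\left(a+\tfrac12\,p\,b^2\right).
\label{eq:c}
\end{equation}

\subsection{The limit system}

We first take $\mu=0$. Then $a$ and $c$ are constant, and we assume that $|c|<a$. By (\ref{eq:en}),
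\[
b'^2=(a^2-c^2)+(1+a\,c)\,b^2-\tfrac14\,a^2\,b^4 .
\]
Define $\omega>0$ and $\nu\in(0,1)$ by
\begin{equation}
1+a\,c=\omega^2\,(1-2\nu),\qquad a^2\,(a^2-c^2)=4\,\omega^4\,\nu\,(1-\nu).
\label{eq:on}
\end{equation}
These relations give $\omega^4=(1+ac)^2+a^2(a^2-c^2)$ and then $\nu$. Conversely, they give $ac$ and then $a^4$ in terms of $(\omega,\nu)$. So $(a,c)\mapsto(\omega,\nu)$ is a diffeomorphism from $\{|c|<a\}$ onto $(0,\infty)\times(0,1)$.

\medskip

Let ${\rm cn}$, $K$ and $E$ be the Jacobi elliptic cosine and the complete elliptic integrals of modulus $\sqrt{1-\nu}$. The standard formulas we use can be found in \cite{Byr-Fri}. The solution with $b(0)=0$ and $b'(0)>0$ is
\[
b(t)=\frac{2\,\omega\,\sqrt{1-\nu}}{a}\ {\rm cn}\,(\omega\,t-K).
\]
Its first positive zero is $T:=2K/\omega$. We write $\av{\cdot}$ for the average over $[0,T]$ and we set $\eta:=E/K$. The average of $(1-\nu)\,{\rm cn}^2={\rm dn}^2-\nu$ is $\eta-\nu$, so that
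\begin{equation}
a^2\,\av{b^2}=4\,\omega^2\,(\eta-\nu).
\label{eq:b2}
\end{equation}
In view of (\ref{eq:sys}) and (\ref{eq:c}), the slow motion of $(a,c)$ for small $\mu$ is governed by
\[
W(a,c):=T\,\left(\av{p}\, ,\ \av{a+\tfrac12\,p\,b^2}\right).
\]

\begin{lemma}
The map $W=(W_1,W_2)$ has a zero in $\{|c|<a\}$ at which its differential is invertible.
\label{le:W}
\end{lemma}
{\bf Proof :} Since $p=c-\frac12ab^2$, (\ref{eq:on}) and (\ref{eq:b2}) give
\[
a\,\av{p}=\omega^2\,(1-2\eta)-1 .
\]
Hence $\{W_1=0\}$ is the curve $\omega^{-2}=1-2\eta$, parameterized by those $\nu$ for which $\eta<1/2$, and $\del_\omega W_1\neq0$ along it. It is enough to prove that the restriction of $W_2$ to this curve has a simple zero.

\medskip

On this curve, $\av{p^2}=-\frac a2\,\av{p\,b^2}$. Multiplying the last equation of (\ref{eq:sys}) by $b$ and integrating by parts, we get $\av{b'^2}=2\av{p^2}-\av{b^2}$. Then (\ref{eq:en}) yields $3\av{p^2}=a^2+2\av{b^2}$, and therefore
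\[
a\,\av{a+\tfrac12\,p\,b^2}=a^2-\av{p^2}=\tfrac23\,\left(a^2-\av{b^2}\right).
\]
Still on this curve, $ac=2\omega^2(\eta-\nu)$. So (\ref{eq:on}) and (\ref{eq:b2}) become
\[
a^4=4\,\omega^4\,(\eta^2-2\eta\nu+\nu),\qquad a^2\av{b^2}=4\,\omega^4\,(1-2\eta)\,(\eta-\nu).
\]
We conclude that $W_2=\frac{8\,T\omega^4}{3\,a^3}\,h(\nu)$, where
\[
h(\nu):=\eta\,(3\eta-1)+2\,\nu\,(1-2\eta).
\]

The formulas for the derivatives of $K$ and $E$ give
\[
\frac{d\eta}{d\nu}=\frac{(\eta-\nu)^2+\nu\,(1-\nu)}{2\,\nu\,(1-\nu)}>0,
\]
and $\eta$ increases from $0$ to $1$ as $\nu$ does. Let $\nu_0<\nu_1$ be the points where $\eta=1/4$ and $\eta=1/3$. We have $E\geq1$ and, by the Cauchy-Schwarz inequality,
\[
K^2\leq\frac\pi2\int_0^{\pi/2}\frac{d\theta}{\cos^2\theta+\nu\sin^2\theta}=\frac{\pi^2}{4\sqrt\nu}.
\]
At $\nu=1/16$, this gives $\eta\geq1/\pi>1/4$. Hence $\nu_0<1/16$, and
\[
h(\nu_0)=\nu_0-\tfrac1{16}<0,\qquad h(\nu_1)=\tfrac23\,\nu_1>0 .
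\]
So $h$ vanishes at some point where $1/4<\eta<1/3$. At such a point
\[
\nu=\frac{\eta\,(1-3\eta)}{2-4\eta}<\frac{\frac13\cdot\frac14}{\frac23}=\frac18,
\]
and it follows that
\[
\frac{dh}{d\nu}=(6\eta-1-4\nu)\,\frac{d\eta}{d\nu}+2-4\eta>0 .
\]
The zero is therefore simple. \hfill $\Box$

\subsection{Closed solutions}

\begin{proposition}
There exists $\tau_0$ such that, for every $\tau\geq\tau_0$, there is a nondegenerate profile curve.
\label{pr:curve}
\end{proposition}
{\bf Proof :} Take $(a,c)$ close to the zero given by Lemma~\ref{le:W} and $\mu$ close to $0$. Consider the solution of (\ref{eq:sys}) whose initial values are $a$, $p=c$, $b=0$ and $b'=\sqrt{a^2-c^2}$. It returns to $\{b=0\}$, with $b'<0$, at a time close to $T$ which depends smoothly on $(\mu,a,c)$. Let $\Psi_\mu(a,c)$ be the value of the pair $(a,c)$ at this time. By (\ref{eq:sys}) and (\ref{eq:c}),
\[
\Psi_\mu={\rm Id}+\mu\,W_\mu,
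\]
where $W_\mu$ is smooth in $(\mu,a,c)$ and $W_0=W$. For small $\mu$, the implicit function theorem provides a zero of $W_\mu$, hence a fixed point of $\Psi_\mu$.

\medskip

Because of the symmetry $b\mapsto-b$, the return map to the section $\{b=0,\ b'>0\}$ of the hypersurface (\ref{eq:en}) is $\Psi_\mu\circ\Psi_\mu$. We have thus found a periodic orbit. The function $a$ stays positive along it, so it defines a profile curve $\gamma$ in $\Pi$. The differential of its return map is
\[
{\rm Id}+2\,\mu\,dW+{\mathcal O}(\mu^2),
\]
where $dW$ is evaluated at the zero of $W$. For small $\mu\neq0$, it does not have the eigenvalue $1$.

\medskip

Finally, the nearby orbits in (\ref{eq:en}) correspond to the solutions $\gamma+\phi\,\vec n$ of (\ref{eq:E}), and $(\phi(0),\del_s\phi(0))$ are coordinates on a section transverse to the flow. The monodromy of $J$ is therefore conjugate to the above differential, and $\gamma$ is nondegenerate. \hfill $\Box$

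\section{The construction}

\subsection{Coils about a closed curve}

Let $\gamma:\R/\ell\Z\to\Pi$ be a closed immersed curve and let $\e>0$ be small. We are given small functions $\phi$ on $\R/\ell\Z$ and $w$ on $\R/\ell\Z\times S^1$, with $w$ even in the second variable $\theta$. In the coordinates $(q,u)$ of \S 2.1, we define
\[
Y(s,\theta):=\Big(\gamma+\big(\phi+\e\,(1+w)\cos\theta\big)\,\vec n\ ,\ \e\,(1+w)\sin\theta\Big).
\]
When $\phi=0$ and $w=0$, this is a tube of radius $\e$ about $\gamma$. The associated {\em coil} is the surface parameterized by
\begin{equation}
P(s,\theta):=R_{\e^2\theta/2}\big(Y(s,\theta)\big),\qquad (s,\theta)\in\R/\ell\Z\times\R .
\label{eq:P}
\end{equation}
It satisfies
\begin{equation}
P(s,\theta+2\pi)=R_{\pi\e^2}\,P(s,\theta),\qquad P(s,-\theta)=S\,P(s,\theta).
\label{eq:sym}
\end{equation}
We orient it by the normal which points away from the rotated copy of $\gamma$. With $\calH$ as in (\ref{eq:H}), we set
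\[
\calN_\e(\phi,w):=\e\,\calH-1 .
\]
By (\ref{eq:sym}), this function is even and $2\pi$-periodic in $\theta$. From now on, a prime denotes $\del_s$, and
\[
D:=\e\,\del_s .
\]

\begin{lemma}
We can write
\[
\calN_\e(\phi,w)=\calF\big(\e,s,\theta\,;\,\phi,\phi',\phi''\,;\,w,Dw,\del_\theta w,D^2w,D\del_\theta w,\del_\theta^2w\big),
\]
where $\calF$ is smooth for all $(s,\theta)$ and for all the other arguments, including $\e$, in a neighborhood of $0$. When $\e=0$ and $\phi=0$, the function $1+\calF$ is the mean curvature of the surface $(\sigma,(1+w)\cos\theta,(1+w)\sin\theta)$ of $\R^3$, with $D$ standing for $\del_\sigma$.
\label{le:F}
\end{lemma}
{\bf Proof :} Let $\nabla$ be the connection of $g$. The isometry $R_{-\e^2\theta/2}$ sends $\del_sP$ and $\e^{-1}\del_\theta P$ to
\[
X_1:=\del_sY,\qquad X_2:=\e^{-1}\del_\theta Y+\tfrac\e2\,Z .
\]
It sends $\e\,\nabla_s\del_sP$, $\nabla_s\del_\theta P$ and $\e^{-1}\nabla_\theta\del_\theta P$ to
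\[
\begin{array}{l}
B_{11}:=\e\,\nabla_s\del_sY,\qquad B_{12}=B_{21}:=\nabla_s\del_\theta Y+\frac{\e^2}2\,\nabla_{\del_sY}Z,\\[3mm]
B_{22}:=\e^{-1}\nabla_\theta\del_\theta Y+\e\,\nabla_{\del_\theta Y}Z+\frac{\e^3}4\,\nabla_ZZ .
\end{array}
\]
Let $(g^{ij})$ be the inverse of the matrix $g_{ij}:=g(X_i,X_j)$, and let $N$ be the unit normal to $X_1$ and $X_2$. Then
\begin{equation}
\e\,\calH=-\sum_{i,j}g^{ij}\,g(B_{ij},N)+\e\,N(\log V).
\label{eq:eH}
\end{equation}

We use the local coordinates $(s,u_1,u)\mapsto(\gamma(s)+u_1\,\vec n(s),u)$. In these coordinates $Y=(s,\phi,0)+\e\,U$, where $U:=(1+w)\,(0,\cos\theta,\sin\theta)$. Hence
\[
X_1=(1,\phi',0)+DU,\qquad X_2=\del_\theta U+\tfrac\e2\,Z .
\]
The vectors $B_{11}$, $B_{12}$ and $B_{22}$ differ from $D^2U$, $D\del_\theta U$ and $\del_\theta^2U$ by $\e$ times smooth functions of the listed arguments. When $\e$, $\phi$ and $w$ vanish, $X_1$ and $X_2$ are orthonormal and $N=(0,\cos\theta,\sin\theta)$. So (\ref{eq:eH}) is a smooth function of these arguments. The last assertion holds because $g$ is Euclidean at the points $(s,0,0)$. \hfill $\Box$

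\subsection{Estimate of the mean curvature of the coil}

\begin{lemma}
For any closed immersed curve $\gamma$,
\[
\calN_\e(0,0)=\e\,\calE(\gamma)\,\cos\theta+\e^2\,F(s,\theta)+{\mathcal O}(\e^3),
\]
where $F$ is smooth, and is even and $\pi$-periodic in $\theta$.
\label{le:exp}
\end{lemma}
{\bf Proof :} We evaluate (\ref{eq:eH}) in the coordinates $(x,y,u)$. By (\ref{eq:fermi}), along $Y$ the metric is Euclidean up to ${\mathcal O}(\e^2)$ and its Christoffel symbols are ${\mathcal O}(\e)$. Set $\vec r:=\cos\theta\,\vec n+\sin\theta\,\del_u$. Then
\[
X_1=(1+\e\,\kappa\cos\theta)\,\vec t,\qquad X_2=\del_\theta\vec r+\tfrac\e2\,k\,\del_u+{\mathcal O}(\e^2),
\]
so that
\[
g_{11}=1+{\mathcal O}(\e),\qquad g_{12}={\mathcal O}(\e^2),\qquad g_{22}=1+\e\,k\cos\theta+{\mathcal O}(\e^2).
\]
Moreover,
\[
B_{11}=-\e\,\kappa\,\vec n+{\mathcal O}(\e^2),\qquad B_{12}={\mathcal O}(\e),\qquad B_{22}=-\vec r+{\mathcal O}(\e^2).
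\]
We have $N=\vec r+{\mathcal O}(\e)$. Since both vectors have length $1+{\mathcal O}(\e^2)$, this implies that $g(\vec r,N)=1+{\mathcal O}(\e^2)$. Therefore
\[
\e\,\calH=\e\,\kappa\cos\theta+(1-\e\,k\cos\theta)+\e\,\cos\theta\,\del_{\vec n}\log V+{\mathcal O}(\e^2),
\]
which gives the first term of the expansion.

\medskip

The substitution $(\e,\theta)\mapsto(-\e,\theta+\pi)$ fixes $Y$, $X_1$ and $B_{12}$, and it changes the signs of $X_2$, $N$, $B_{11}$ and $B_{22}$. So it leaves (\ref{eq:eH}) unchanged, and the coefficient of $\e^2$ is $\pi$-periodic. \hfill $\Box$

\medskip

For the rest of the paper, we fix an integer $\tau\geq\tau_0$ and we take for $\gamma$ the curve given by Proposition~\ref{pr:curve}. Only the modes $\cos(2j\theta)$ occur in $F$. Hence there is a smooth function $w_*$, even and $\pi$-periodic in $\theta$, such that
\begin{equation}
(\del_\theta^2+1)\,w_*=F .
\label{eq:wstar}
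\end{equation}
Our approximate solution is the coil $\Sigma_\e$ which corresponds to $(\phi,w)=(0,\e^2w_*)$.

\subsection{The linearized operator}

\begin{lemma}
The differential of $\calN_\e$ at $(0,0)$ has the form
\begin{equation}
(\phi,w)\longmapsto-(D^2+\del_\theta^2+1)\,w+\e\,A\,w+\e\,(J\phi)\cos\theta+\e^2\,M_\e(\phi,w).
\label{eq:lin}
\end{equation}
Here $A$ is a second order operator in $D$ and $\del_\theta$ whose coefficients are smooth functions of $(s,\theta)$. The term $M_\e(\phi,w)$ is a linear combination of $\phi,\phi',\phi''$ and of the $D^i\del_\theta^jw$ with $i+j\leq2$, whose coefficients are smooth functions of $(\e,s,\theta)$.
\label{le:lin}
\end{lemma}
{\bf Proof :} The terms in $w$ are obtained by expanding in $\e$ the coefficients given by Lemma~\ref{le:F}, since the linearized mean curvature of the unit cylinder is $-(\del_\sigma^2+\del_\theta^2+1)$.

\medskip

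By the same lemma, the derivative with respect to $\phi$ is a combination of $\phi$, $\phi'$ and $\phi''$ with coefficients smooth in $(\e,s,\theta)$. So it suffices to check that, for each fixed smooth $\phi$, this derivative is $\e\,(J\phi)\cos\theta+{\mathcal O}(\e^2)$.

\medskip

We compare two families of coils, indexed by a small parameter $\lambda$. The first one is built on $\gamma$ with the data $(\lambda\phi,0)$. The second one is built on $\gamma_\lambda:=\gamma+\lambda\,\phi\,\vec n$ with the data $(0,0)$, and is still parameterized by $(s,\theta)$. By Lemma~\ref{le:exp} applied to $\gamma_\lambda$, the derivative of $\e\calH$ along the second family is $\e\,(J\phi)\cos\theta+{\mathcal O}(\e^2)$.

\medskip

The normal of $\gamma_\lambda$ is $\vec n-\lambda\,\phi'\,\vec t+{\mathcal O}(\lambda^2)$. Hence, at $\lambda=0$, the two variations of $P$ differ by the tangent vector field
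\[
\frac{\e\,\phi'\cos\theta}{1+\e\,\kappa\cos\theta}\ \del_sP .
\]
The two derivatives of $\e\calH$ then differ by the same multiple of $\del_s\calN_\e(0,0)$, and this is ${\mathcal O}(\e^3)$. \hfill $\Box$

\section{Perturbation of $\Sigma_\e$}

\subsection{Mapping properties}

We fix $\alpha\in(0,1)$. The constants $C$ below do not depend on $\e$. Any function $f(s,\theta)$ which is even in $\theta$ is decomposed as
\[
f=f_0(s)+f_1(s)\cos\theta+f_\perp,
\]
where $f_\perp$ collects the modes $\cos(j\theta)$ with $j\geq2$.

\begin{definition}
The space $\calC^{j,\alpha}_\e$ consists of the $\calC^{j,\alpha}$ functions on $\R/\ell\Z\times S^1$ which are even in $\theta$. Its norm $\|\cdot\|_{j,\alpha}$ is the usual H\"older norm in the variables $(s/\e,\theta)$. The space $\calX_\e$ consists of the pairs $(\phi,w)\in\calC^{2,\alpha}(\R/\ell\Z)\times\calC^{2,\alpha}_\e$ for which $w_1=0$. Its norm is
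\[
\|(\phi,w)\|:=\|\phi\|_*+\|w\|_{2,\alpha},\qquad\mbox{where}\qquad \|\phi\|_*:=\|\phi\|_{0,\alpha}+\|\phi'\|_{0,\alpha}+\|\phi''\|_{0,\alpha}.
\]
\end{definition}

The projections onto $f_0$, $f_1$ and $f_\perp$ are bounded uniformly in $\e$. By Lemma~\ref{le:F}, $\calN_\e$ is a smooth map from a ball of fixed radius in $\calX_\e$ into $\calC^{0,\alpha}_\e$, and on this ball
\begin{equation}
\|d^2\calN_\e\|\leq C .
\label{eq:quad}
\end{equation}
Since $\calE(\gamma)=0$, it follows from Lemma~\ref{le:exp}, Lemma~\ref{le:lin} and (\ref{eq:wstar}) that
\begin{equation}
\|\calN_\e(0,\e^2w_*)\|_{0,\alpha}\leq C\,\e^3 .
\label{eq:err}
\end{equation}
Let $\calL_\e$ be the differential of $\calN_\e$ at $(0,\e^2w_*)$. By (\ref{eq:quad}), it still has the form (\ref{eq:lin}), for some operator $M_\e:\calX_\e\to\calC^{0,\alpha}_\e$ which is bounded uniformly in $\e$.

\medskip

The resonances come from the functions which do not depend on $\theta$. For such a function, the average in $\theta$ of the first two terms of (\ref{eq:lin}) is
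\[
L_\e\,w_0:=-(D^2+1)\,w_0+\e\,(A_2D^2+A_1D+A_0)\,w_0,
\]
where the $A_j$ are smooth functions of $s$. We set
\[
\beta:=\tfrac12\,\big(A_1-i\,(A_0-A_2)\big),\qquad \vartheta:={\rm Im}\int_0^\ell\beta\,ds,
\]
and we only consider those $\e$ for which
\begin{equation}
\cos\left(\frac\ell\e+\vartheta\right)<0 .
\label{eq:gap}
\end{equation}

\begin{lemma}
If $\e$ is small and satisfies (\ref{eq:gap}), then $L_\e$ is invertible on $\ell$-periodic functions, and
\[
\|w_0\|_{2,\alpha}\leq C\,\e^{-1}\,\|L_\e w_0\|_{0,\alpha}.
\]
\label{le:zero}
\end{lemma}
{\bf Proof :} In terms of $z:=Dw_0+i\,w_0$, the equation $L_\e w_0=f$ is a real linear system
\[
z'=\frac i\e\,z+\beta\,z+\bar\beta\,\bar z+{\mathcal O}(\e\,|z|)-\frac{f}{\e\,(1-\e A_2)} .
\]
When $f=0$, we have $\big|(|z|^2)'\big|\leq C\,|z|^2$. So the propagators of the homogeneous system are bounded on $[0,\ell]$, uniformly in $\e$. Still for $f=0$, the function $\xi:=z\,\exp\big(-is/\e-\int_0^s\beta\big)$ solves
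\[
\xi'=e^{-2is/\e}\,\tilde\beta\,\bar\xi+{\mathcal O}(\e\,|\xi|),
\]
where $\tilde\beta$ is smooth and does not depend on $\e$. Both $\xi$ and $\xi'$ are bounded by $C\,|\xi(0)|$, and one integration by parts gives $|\xi(\ell)-\xi(0)|\leq C\,\e\,|\xi(0)|$.

\medskip

Hence, up to ${\mathcal O}(\e)$, the monodromy is the multiplication by $\exp\big(i\ell/\e+\int_0^\ell\beta\big)$. By (\ref{eq:gap}), this number has negative real part, so its distance to $1$ is at least $1$. The variation of constants formula now shows that, for each periodic $f$, there is a unique periodic solution, and that $\sup|z|\leq C\,\e^{-1}\sup|f|$. The bounds for $D^2w_0$ are read from the equation. \hfill $\Box$

\begin{proposition}
If $\e$ is small and satisfies (\ref{eq:gap}), then $\calL_\e:\calX_\e\to\calC^{0,\alpha}_\e$ is an isomorphism and $\|\calL_\e^{-1}\|\leq C\,\e^{-1}$.
\label{pr:inv}
\end{proposition}
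{\bf Proof :} We first consider the decoupled operator
\[
\calL^0_\e(\phi,w):=L_\e\,w_0+\e\,(J\phi)\cos\theta-(D^2+\del_\theta^2+1)\,w_\perp .
\]
Its first block is inverted by Lemma~\ref{le:zero}.

\medskip

Since $\gamma$ is nondegenerate, $J$ is invertible on periodic functions and $\|\phi\|_{\calC^2}\leq C\sup|J\phi|$. This bounds $\|\phi\|_{0,\alpha}$ and $\|\phi'\|_{0,\alpha}$. Solving for $\phi''$, we then get $\|\phi\|_*\leq C\,\|J\phi\|_{0,\alpha}$.

\medskip

In the variable $\sigma=s/\e$, the third block acts on the mode $\cos(j\theta)$ as $-\del_\sigma^2+j^2-1$, and $j^2-1\geq3$. On the whole cylinder $\R\times S^1$, its Green's function on these modes decays exponentially in $\sigma$. By Schauder's estimates, it has a bounded inverse from $\calC^{0,\alpha}$ to $\calC^{2,\alpha}$. This inverse commutes with translations, so it preserves periodic functions, with a bound which does not depend on the period.

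\medskip

Thus $\calL^0_\e$ is an isomorphism. By (\ref{eq:lin}),
\[
(\calL_\e-\calL_\e^0)(\phi,w)=\e\,\big(Aw-(Aw_0)_0\big)+\e^2\,M_\e(\phi,w).
\]
Note that the average in $\theta$ of the first term on the right is $\e\,(Aw_\perp)_0$, which does not involve $w_0$. Take $\lambda\in[0,1]$, and set
\[
f:=\big(\calL^0_\e+\lambda\,(\calL_\e-\calL^0_\e)\big)(\phi,w).
\]
Projecting this identity on the three blocks, we obtain
\[
\begin{array}{rll}
\|w_\perp\|_{2,\alpha}&\leq&C\,\big(\|f\|_{0,\alpha}+\e\,\|(\phi,w)\|\big),\\[2mm]
\|w_0\|_{2,\alpha}&\leq&C\,\big(\e^{-1}\|f\|_{0,\alpha}+\|w_\perp\|_{2,\alpha}+\e\,\|(\phi,w)\|\big),\\[2mm]
\|\phi\|_*&\leq&C\,\big(\e^{-1}\|f\|_{0,\alpha}+\|w\|_{2,\alpha}+\e\,\|(\phi,w)\|\big).
\end{array}
\]
We insert the first inequality in the second one, and then both in the third one. This gives
\[
\|(\phi,w)\|\leq C\,\e^{-1}\|f\|_{0,\alpha}+C\,\e\,\|(\phi,w)\| .
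\]
For small $\e$, the last term is absorbed by the left hand side. The resulting estimate is uniform in $\lambda$, and the method of continuity completes the proof. \hfill $\Box$

\subsection{The nonlinear problem}

We are ready to state and prove our main result.

\begin{theorem}
For each integer $\tau\geq\tau_0$, there exists $\e_0>0$ with the following property. If $\e\in(0,\e_0)$ satisfies (\ref{eq:gap}) and if $\e^2$ is rational, then $\Sigma_\e$ can be perturbed into an immersed torus of $Q$ whose orbit under $G_t$ is an immersed three-dimensional torus of $\R^4$ with constant mean curvature $1/\e$.

In particular, $T^3$ admits infinitely many pairwise nonhomothetic constant mean curvature immersions in $\R^4$.
\label{th:main}
\end{theorem}
{\bf Proof :} Set $\chi_*:=(0,\e^2w_*)$. The equation $\calN_\e(\chi_*+\chi)=0$ says that $\chi\in\calX_\e$ is a fixed point of
\[
\chi\longmapsto\chi-\calL_\e^{-1}\,\calN_\e(\chi_*+\chi).
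\]
By (\ref{eq:err}) and Proposition~\ref{pr:inv}, the image of $0$ has norm at most $C_0\,\e^2$, for some $C_0$ independent of $\e$. By (\ref{eq:quad}), the Lipschitz constant of this map on the closed ball of radius $2\,C_0\,\e^2$ is at most $C\,\e$. For small $\e$, the map is therefore a contraction of this ball. We obtain $(\phi,w)\in\calX_\e$ such that
\[
\calN_\e(\phi,w)=0\qquad\mbox{and}\qquad\|(\phi,w)\|\leq C\,\e^2 .
\]
The same estimates show that the differential of $\calN_\e$ at this solution is an isomorphism. The corresponding coil $P$ is a $\calC^{2,\alpha}$ immersion in $Q$, on which $\calH=1/\e$.

\medskip

Write $\e^2=2j/m$, where $j$ and $m$ are positive integers. By (\ref{eq:sym}), $P$ is $2\pi m$-periodic in $\theta$. According to \S 2.1, the map
\[
(s,\theta,t)\longmapsto G_t\big(P(s,\theta)\big)
\]
is then an immersion of $\R/\ell\Z\times\R/2\pi m\Z\times\R/2\pi\Z$ in $\R^4$ with mean curvature $1/\e$. By elliptic regularity, the hypersurface is locally the graph of a smooth function. These graphs define a smooth structure which is $\calC^2$ equivalent, hence diffeomorphic, to the standard one on $T^3$.

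\medskip

The set defined by (\ref{eq:gap}) is open and accumulates at $0$. So it contains a sequence of numbers which tend to $0$ and whose squares are rational. Along this sequence, the diameter of the image stays bounded from below, and the product of the diameter by the mean curvature tends to infinity. This product is invariant under homotheties and rigid motions, which proves the last statement. \hfill $\Box$

\medskip

The invertibility of the linearized operator allows us to change the ambient metric.

\begin{corollary}
Let $\tilde g$ be a smooth Riemannian metric near $0\in\C^2$ which is invariant under the rotations of each factor and under $(z_1,z_2)\mapsto(\bar z_1,\bar z_2)$. Then, for every sufficiently large $H$, there is an immersion of $T^3$ with constant mean curvature $H$ with respect to $\tilde g$. This applies to real hyperbolic $4$-space, to the complex hyperbolic plane and to an open hemisphere of $S^4$.
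\label{co:amb}
\end{corollary}
{\bf Proof :} After rescaling $z_1$ and $z_2$, we may assume that $\tilde g$ is Euclidean at $0$. Let $\tilde g_\delta$ be the metric whose coefficients at $z$ are those of $\tilde g$ at $\delta z$. On any compact set, it is defined for small $\delta$, it depends smoothly on $\delta$, and it is Euclidean for $\delta=0$. The quotient metric and the orbit length which it induces on $Q$ are invariant under $R_\beta$ and $S$.

\medskip

Fix one value of $\e$ as in Theorem~\ref{th:main} and keep the parameterization (\ref{eq:P}). Computing $\calH$ with respect to $\tilde g_\delta$, we get a smooth deformation of $\calN_\e$, which still takes its values in $\calC^{0,\alpha}_\e$. The implicit function theorem provides a zero for all small $\delta$. For $\delta>0$, the image of the resulting torus under $z\mapsto\delta z$ has mean curvature $1/(\delta\e)$ with respect to $\tilde g$. \hfill $\Box$

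\end{document}
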